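\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\W}{\widetilde}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
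\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title[A surface with disconnected stability manifold]
{A smooth projective surface with infinitely many components of Bridgeland stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bridgeland stability, surfaces, mass-Hom bound, property (T).}
\subjclass{Primary 14F08; Secondary: 14J29, 14J60, 22D55}

\begin{abstract}
We construct a simply connected minimal surface of general type whose space of
Bridgeland stability conditions has infinitely many connected components. For smooth
projective varieties, such examples were known only in dimension at least three.
The new stability conditions satisfy the support property for the full numerical
Grothendieck group but have no mass-Hom bound. Hence the conjecture of
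Halpern-Leistner and Robotis fails even with full support. The construction rotates
a rigid vector bundle whose normalized class is a limit of classes of other stable
bundles. These bundles come from representations of a group with property (T).
\end{abstract}

\maketitle

\section{\bf Introduction}

Bridgeland \cite{Bri1} attached to a smooth complex projective variety $X$ a complex
manifold $\Stab(X)$ of stability conditions on $\D^b(X)$. For curves, $\Stab(X)$ is
contractible \cite{Bri1, Oka, Mac}. For surfaces, stability conditions were constructed
by Bridgeland \cite{Bri2} and Arcara--Bertram \cite{AB}. Lo and Qin \cite{LQ} studied
their mini-walls and identified the moduli spaces at large volume with Gieseker and
Uhlenbeck spaces. These stability conditions are geometric, that is, all skyscraper
sheaves are stable of the same phase. The geometric locus of a surface was described
by Dell \cite{Del} and is contractible by Rekuski \cite{Rek}. The whole of $\Stab(X)$
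has been studied for surfaces with finite Albanese map \cite{FLZ}, for certain fibered
surfaces \cite{DV}, and for K3 surfaces, where the autoequivalences act transitively
on the components \cite{K3}.

In higher dimension, Nordskova \cite{Nor} found the first smooth projective varieties
with $\Stab(X)$ disconnected, and Ouchi and Yoshida \cite{OY} gave examples in every
dimension at least three. Both papers use orthogonal spherical objects with the same
numerical class, which can exist only in odd dimension. A related problem concerns
moduli spaces. Halpern-Leistner and Robotis \cite{HLR} conjectured that every stability
condition on $\D^b(X)$ has a {\it mass-Hom bound}, and showed that such a bound gives
proper moduli spaces. A counterexample on Mumford's ruled surface appears in \cite{MH},
where the conjecture is restated for stability conditions with full numerical support.

In this paper, we show that connectedness and the restated conjecture both fail for
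surfaces. Throughout, $\Stab(X)$ consists of the numerical stability conditions with
the support property for the full numerical Grothendieck group.

\begin{theorem} \label{Intro-thm1}
There exist a simply connected minimal smooth projective surface $X$ of general type
and $\tau_2, \tau_4, \tau_6, \ldots \in \Stab(X)$ with the following properties.
\begin{enumerate}
\item[(i)] The $\tau_n$ lie in pairwise distinct connected components. Any finite
number of them can be chosen to have the same central charge.
\item[(ii)] No $\tau_n$ has a mass-Hom bound.
\item[(iii)] No autoequivalence takes the component of $\tau_n$ to a component
containing a geometric stability condition.
\end{enumerate}
\end{theorem}

Thus two is the smallest dimension in which $\Stab(X)$ can be disconnected, and the
chambers studied in \cite{LQ} need not lead, by wall-crossing and autoequivalences,
to all stability conditions on a surface. We make no claim about the topology of the
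individual components.

The main idea is as follows. A rigid stable object $S$ can be rotated, by repeated
tilting, when its mass is small compared with that of the other stable objects
(compare \cite{Woo, BPPW}). We consider instead an $S$ whose normalized class is a limit
of classes of other stable objects, which approach it within a sharp cone. We call
this a {\it corner} (Definition~\ref{corner}). A corner can still be rotated through
any number of full turns, but the results are at infinite distance from each other.

\begin{theorem} \label{Intro-thm2}
Let $\sigma$ be a stability condition on $\D$ having a corner at $S$. Assume that
$\chi(S,S) \ge 2$, and that for some $\eta > 0$ we have $\Hom(E, S[j]) = 0$ whenever
$\phi^+(E) \le \eta$ and $j \ge 3$. Then $\Stab(\D)$ has infinitely many components
in which no stability condition has a mass-Hom bound.
\end{theorem}

It remains to find a corner on a surface. We first find one for a finite dimensional
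algebra. The sharp cone comes from a nonlinear form of the method of Garland and \.Zuk
\cite{Gar, Zuk}, applied to King's metrics \cite{Kin} and to the generating subgroups
used by Ershov and Jaikin-Zapirain \cite{EJ}. The limit is not attained because of a
phenomenon discovered by Magee and de la Salle \cite{MS} for
$\SL_2(\Z) \subset \SL_4(\Z)$: every finite dimensional representation of the large
group has a vector fixed by the small one. We then realize the modules over our algebra
as equivariant unipotent bundles on a surface.

Sect.~2 contains the definitions and a lemma which transfers corners from one category
to another. Theorem~\ref{Intro-thm2} is proved in Sect.~3. The algebra is constructed in
Sect.~4 and replaced by an incidence algebra in Sect.~5. In Sect.~6, we construct the
surface and prove Theorem~\ref{Intro-thm1}.

\bigskip\noindent
{\bf Conventions}: The base field is $\C$. We write $\hom$ and $\ext^j$ for the
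dimensions of $\Hom$ and $\Ext^j$. The letters $c$ and $C$ denote positive constants
which may change from line to line and never depend on the variable object.
For a matrix, $\|\cdot\|$ is the unnormalized Hilbert--Schmidt norm.

\section{\bf Preliminaries}

\subsection{\bf Stability conditions and mass-Hom bounds} \label{subsect_Stab}

A {\it directed algebra} is a quotient of the path algebra of a finite acyclic quiver.
In this paper $\D$ is the bounded derived category of a smooth projective variety,
possibly equivariant for a finite group, or of a directed algebra. It has a Serre
functor and a classical generator $F_*$. Fix a norm $\|\cdot\|$ on its real numerical
Grothendieck group. A linear form on this group is {\it rational} if it takes rational
values on objects.

A stability condition $\sigma = (Z, \cP)$ is required to satisfy $\|E\| \le C|Z(E)|$ for
semistable $E$. The mass $m_\sigma(E)$ is the sum of $|Z|$ over the HN factors of $E$.
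By \cite{Bri1}, every small deformation of $Z$ lifts to a deformation of $\sigma$, and
$m_\sigma/m_{\sigma'}$ is bounded if $\sigma$ and $\sigma'$ lie in the same component.

Put $|E| = \sum_j \hom(F_*, E[j])$. This is subadditive in triangles. Up to constants,
it bounds $\|E\|$, $\sum_j \ext^j(F, E)$ and $\sum_j \ext^j(E, F)$ for each fixed $F$.
We say that $\sigma$ has a {\it mass-Hom bound} if $|E| \le C m_\sigma(E)$ for all $E$.
This is equivalent to the definition in \cite{HLR}, and depends only on the component of
$\sigma$. The long exact sequence shows that if $P$ lies in a heart, then on short exact
sequences in that heart
\begin{equation} \label{superadd}
\hom(P, -) \text{ is subadditive}, \quad
\hom(P, -) - \ext^1(P, -) \text{ is superadditive}.
\end{equation}

Let $\omega$ be an integral ample class on a smooth projective surface. Following
\cite{Bri2, AB} (this is the case $\beta = 0$, $m = 1$ of \cite{LQ}), there is a stability
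condition $\sigma_\omega$ with central charge
\begin{equation} \label{Zomega}
Z(E) = \frac{\omega^2}{2} \rk(E) - \ch_2(E) + i \, c_1(E) \cdot \omega.
\end{equation}
Its heart $\cP((0,1])$ is the tilt of the category of coherent sheaves at slope $0$.
Its stable objects of phase $0$ are the slope-stable bundles of slope $0$ and the objects
$T[-1]$ with $T$ a simple $0$-dimensional sheaf. Every geometric stability condition on a
surface has a mass-Hom bound \cite[Sects.~1.2 and 1.3]{LLL}. If a finite group $G$ acts and
fixes $\omega$, the same construction applies to $G$-sheaves, an equivariant object
being semistable exactly when the underlying object is \cite{MMS}. The mass-Hom bound is
inherited, and it implies the support property for the equivariant numerical
Grothendieck group.

For a directed algebra $\Lambda$ and a linear form $\theta$, let $\sigma_\theta$ be the
stability condition with $Z = \dim + i\theta$ and $\cP((-1/2, 1/2]) = \md \Lambda$.
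It has a mass-Hom bound. The {\it slope} of a module is $\theta/\dim$. A module is
{\it $\eps$-semistable} if all its HN slopes lie in $[-\eps, \eps]$, and
{\it $\theta$-semistable} if they are all $0$.

\subsection{\bf Corners and exposed subcategories}

In the next two definitions, $\sigma = (r + i\theta, \cP)$ has a mass-Hom bound and
$\theta$ is rational.

\begin{definition} \label{corner}
Let $S$ be stable of phase $0$, with class $\delta$, and let $\|E\|_\delta$ be the distance
from the class of $E$ to $\R\delta$. We say that $\sigma$ has a {\it corner} at $S$ if there
are a rational form $\lambda$ with $\lambda(\delta) = 0$ and an $\eta > 0$ such that
\begin{enumerate}
\item[(C1)] $\lambda(E) \ge \|E\|_\delta$ for all $E \in \cP((-\eta, \eta))$;
\item[(C2)] every $E \in \cP(0)$ with $\lambda(E) = 0$ is a direct sum of copies of $S$;
\item[(C3)] for every $\eps > 0$ there is a nonzero $E \in \cP((-\eps, \eps))$ with
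$\lambda(E) + \hom(E, S) \le \eps \, r(E)$.
\end{enumerate}
A directed algebra {\it has a corner} if some $\sigma_\theta$ has one.
\end{definition}

Note that (C2) implies $\Ext^1(S, S) = 0$. We may always multiply $\lambda$ by a positive
integer, so it suffices to check (C1) up to a constant.

\begin{definition} \label{exposed}
Let $\cW \subset \cP(0)$ be the extension closure of finitely many stable objects with
linearly independent classes. Then $\cW$ is {\it exposed} if there are a rational form $\nu$
vanishing on $\cW$ and $c, \eta_0 > 0$ such that $\nu(E) \ge c\|E\|$ for every stable
$E \notin \cW$ with phase in $(-\eta_0, \eta_0)$.
\end{definition}

\begin{lemma} \label{transfer}
Let $\cW$ be exposed for $\sigma = (r + i\theta_0, \cP)$, and let $\cW \cong \md \Lambda$
where $\Lambda$ has a corner. Then $\sigma$ has arbitrarily small deformations, with the
same real part $r$, which have a corner at an object of $\cW$.
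\end{lemma}
\begin{proof}
Let $\theta, \lambda, S$ be the data of the corner of $\Lambda$, and extend $\theta$ and $\lambda$
to rational forms for $\D$. Fix a small rational $s > 0$, and let $\sigma'$ be the deformation
with central charge $r + i(\theta_0 + s\theta)$. The $\sigma'$-stable factors of an object of
$\cW$ lie in $\cP((-\eta_0, \eta_0))$. There $\nu \ge 0$, with equality only on $\cW$.
So these factors lie in $\cW$, and on $\cW$ the $\sigma'$-stability is slope stability for
$\theta/r$. Note that $r$ and $\dim$ are comparable on $\cW$.

Fix a small $\mu_1 > 0$. Let $E$ be $\sigma'$-semistable of phase near $0$, with
$\theta_0(E) + s\theta(E) = s\mu\, r(E)$ and $|\mu| \le \mu_1$. Then
$E \in \cP((-\eta_0, \eta_0))$, and its $\sigma$-stable factors outside $\cW$ have total mass
$O(\nu(E))$. The left exact functor $\Hom(-, E)$ on $\cW$ is represented by some $M \in \cW$.
Apply \eqref{superadd} to the indecomposable projectives $P$ of $\cW$, which have no
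$\Ext^1$ to objects of $\cW$. With the mass-Hom bound, this gives
$$
\|[M] - [E]\| = O(\nu(E)), \qquad \text{hence} \qquad
\theta(M) - \mu\, r(M) = O(\nu(E)).
$$
Every nonzero subobject of $M$ has a nonzero map to $E$. So all HN slopes of $M$ for
$\theta/r$ are at most $\mu$, and the HN factors of slope less than $\mu - \mu_1$ have total
dimension $O(\nu(E))$. Condition (C1) for $\Lambda$ applies to the other factors. Therefore
$$
\lambda(E) + C\nu(E) \ge c\|E\|_\delta + \nu(E)
$$
for a suitable integer $C$. This proves (C1) for $\lambda' = \lambda + C\nu$. It also shows
that $\lambda'(E) = 0$ forces $E \in \cW$. So (C2) and (C3) follow from those for $\Lambda$.
\end{proof}

\section{\bf Rotating a corner}

In this section $\sigma = (r + i\theta, \cP)$ has a corner at $S$. We assume that
$\eta < 1/4$ and
\begin{equation} \label{hyp}
\chi(S,S) \ge 2, \qquad \Hom(E, S[j]) = 0 \ \text{ if } \phi^+(E) \le \eta, \ j \ge 3.
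\end{equation}
We scale $\lambda$ so that it is integral and $\lambda \ge |\theta|$ on $\cP((-\eta, \eta))$.

\begin{lemma} \label{heart}
There is a bounded heart $\cH \subset \cP((-1, 1])$ with extension closed subcategories
$\cC^+, \cC^0, \cC^-$ such that
\begin{enumerate}
\item[(i)] every $F \in \cH$ has a filtration with subobject $F^+ \in \cC^+$, middle factor
$F^0 \in \cC^0$ and quotient $F^- \in \cC^-$, and $\Hom(\cC^+, \cC^0) = 0$;
\item[(ii)] on $\cC^\pm$ we have $\pm\theta \ge 2\lambda \ge 0$ and $|F| \le C|\theta(F)|$;
\item[(iii)] on $\cC^0$ we have $\|F\|_\delta \le C\lambda(F)$, and
$\cP((-\eta, \eta)) \subset \cC^0$;
\item[(iv)] if $\lambda(F) = 0$, then $F^- = 0$ and $F^0$ is a direct sum of copies of $S$;
moreover $S$ is simple in $\cH$;
\item[(v)] $\theta$ is bounded above on the subobjects of any given $F \in \cH$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cB = \cP((0,1])$. It is noetherian, since $\theta$ is discrete and $\cP(1)$ has finite
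length. By (C1), $\lambda \le 0$ on $\cP(1)$. So $\lambda + i\theta$ is a weak stability function
on $\cB$, and has HN filtrations (as in \cite[Sect.~3.2]{BMT}). Put $\rho = \lambda/\theta$,
with $\rho = -\infty$ if $\theta = 0$. Along an HN filtration, $\rho$ increases.

Let $\cH$ be the tilt of $\cB$ generated by the $\rho$-semistable $E$ with $\rho \ge 0$ and the
$E[-1]$ with $E$ $\rho$-semistable and $\rho(E) < 0$. Let $\cC^+$, $\cC^-$, $\cC^0$ be generated
by those of these objects with $\rho(E) \in [0, 1/2]$, with $\rho(E) \in [-1/2, 0)$, and with
$|\rho(E)| > 1/2$ respectively. Then (i) is clear.

We have $\rho \ge 1$ on $\cP((0, \eta))$ and $\rho \le -1$ on $\cP((1-\eta, 1])$. The first
category is closed under subobjects in $\cB$ and the second under quotients. This gives the
inclusion in (iii). Let $E$ be $\rho$-semistable. If $\rho(E) > -1$, then $E$ has no
$\sigma$-HN factor of phase $> 1 - \eta$. If $\rho(E) < 1$, it has none of phase $< \eta$.
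The factors with phase in $[\eta, 1 - \eta]$ have total mass at most $C\theta(E)$. For
$|\rho(E)| \le 1/2$ this proves (ii). For $|\rho(E)| > 1/2$, (C1) gives
$\|E\|_\delta \le |\lambda(E)| + C\theta(E) \le C|\lambda(E)|$, which proves (iii).

The first part of (iv) follows from (C2). So an object with $\lambda = 0$ has $\theta \ge 0$,
with equality only for sums of copies of $S$. Hence $S$ is simple. Finally, if $A \subset F$,
then $H^0_{\cB}(A) \subset H^0_{\cB}(F)$, so $\theta(A) \le \theta(H^0_{\cB}(F))$.
\end{proof}

Put $\cH_0 = \cH$. Suppose that $S[j]$ is simple in the heart $\cH_j$. Since
$\Ext^1(S, S) = 0$, the category $\mathcal T_j = \{E \in \cH_j \mid \Hom(E, S[j]) = 0\}$ and the
sums of copies of $S[j]$ form a torsion pair. Let $\cH_{j+1} = \langle S[j+1], \mathcal T_j \rangle$
be the tilt. Then $S[j+1]$ is simple in $\cH_{j+1}$, and
\begin{equation} \label{Tj}
\mathcal T_j = \{E \in \cH_{j+1} \mid \Hom(S[j+1], E) = 0\}.
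\end{equation}
Each $\cH_j$ induces a t-structure on the Verdier quotient $\D/\langle S \rangle$, whose heart is
the Serre quotient of $\cH_j$ by $S[j]$. This heart $\overline\cH$ does not depend on $j$.
The functions $\lambda$, $\theta$ and $\|\cdot\|_\delta$ are defined on $\overline\cH$.

For $F \in \cH$, put $F_{-1} = F$ and define $F_j$ for $j \ge 0$ by the triangle
\begin{equation} \label{Fj}
F_j \to F_{j-1} \to S[j] \otimes \Hom(F_{j-1}, S[j])^*.
\end{equation}
By induction, $F_j \in \mathcal T_j \subset \cH_j \cap \cH_{j+1}$. For $j \ge 1$ it is an extension
of $F_{j-1}$ by copies of $S[j-1]$, so also $F_j \in \cH_{j-1}$.

From now on $n \ge 2$ is even, and constants may depend on $n$.

\begin{lemma} \label{lift}
Let $E \in \cH_n$ with $\Hom(S[n], E) = 0$ be isomorphic in $\overline\cH$ to $F \in \cH$.
Then $|E| \le C|F|$, and $\Hom(E, S[m]) = 0$ for $m \ge n + 2$.
\end{lemma}
\begin{proof}
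Since $F_{n-1} \in \cH_{n-2} \cap \cH_n$, both $\Hom(S[n], F_{n-1})$ and $\Ext^1(S[n], F_{n-1})$
vanish. So the isomorphism in $\overline\cH$ lifts to a map $E \to F_{n-1}$. This gives an exact
sequence $0 \to E \to F_{n-1} \to S[n]^{\oplus h} \to 0$ in $\cH_n$, where
$h \le \hom(F_{n-1}, S[n])$. Together with \eqref{Fj}, it yields $|E| \le C|F|$. It also shows
that $E$ is an iterated extension of $F$ and objects $S[j]$ with $j \le n-1$. As
$\phi^+(F) \le 1$ and $n + 2 \ge 4$, the vanishing follows from \eqref{hyp}.
\end{proof}

\begin{proposition} \label{taun}
For all sufficiently small $t > 0$, the heart $\cH_n$ and the central charge
$W = -(\theta + t r) + i\lambda$ define a stability condition $\tau_n$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{heart}~(ii) and \ref{lift}, for small $t$ we have
\begin{equation} \label{cone}
\mp \re W(E) \ge |\theta(E)|/2 \ge \lambda(E)
\end{equation}
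whenever $E \in \cH_n$ has no subobject $S[n]$ and is isomorphic in $\overline\cH$ to an object
of $\cC^\pm$. Such a nonzero $E$ has $\theta(E) \ne 0$. Also $W(S[n]) < 0$, because $n$ is even.
So Lemma~\ref{heart}~(iv) shows that $W$ is a stability function on $\cH_n$.

Consider an ascending chain of subobjects of an object of $\cH_n$. First $\lambda$ becomes
constant along the chain. Then $\theta$ is nondecreasing, and becomes constant by
Lemma~\ref{heart}~(v). After that the successive quotients are sums of copies of $S[n]$,
and the chain stops since Hom spaces are finite dimensional. Thus $\cH_n$ is noetherian.
As $\lambda$ is discrete, HN filtrations exist \cite[Proposition~B.2]{BM}.

Let $E \not\cong S[n]$ be stable, so that $\Hom(S[n], E) = 0$. Lift the outer factors of the
filtration in Lemma~\ref{heart}~(i) to a subobject $E^+$ and a quotient $E^-$ of $E$, neither
having $S[n]$ as a subobject. Then
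$$
\|E\|_\delta \le C\big(\lambda(E) + |\theta(E^+)| + |\theta(E^-)|\big).
$$
If $E^+ \ne 0$, then its phase is at least $3/4$ by \eqref{cone}, and so is that of $E$. Hence
$E^- = 0$ and $\re W(E/E^+) \le 0$, which gives $|\theta(E^+)| \le 2|W(E)|$. In the same way,
if $E^- \ne 0$, then $E^+ = 0$ and $|\theta(E^-)| \le 2|W(E)|$. In all cases
$\|E\|_\delta \le C|W(E)|$. Since $W(\delta) \ne 0$, the support property follows.
\end{proof}

\begin{lemma} \label{unbounded}
For all sufficiently small $t > 0$, the ratio $\ext^1(S[n], B)/|W(B)|$ is unbounded as $B$
runs through the $\tau_n$-stable objects of $\cH_n$.
\end{lemma}
\begin{proof}
Take $F$ as in (C3) with $\eps$ small, and put $\ell = \lambda(F) \le \eps\, r(F)$. Then
$F \in \cC^0$. Below, $O(\ell)$ may depend on $t$ but not on $F$ or $\eps$, while $C$ does not
depend on $t$. With $a = \chi(S,S)$, every object $E$ satisfies
\begin{equation} \label{chi}
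|\chi(E, S) - a\, r(E)/r(\delta)| \le C\|E\|_\delta.
\end{equation}

\medskip
{\bf Step 1.} Put $V = F_{n-1} \in \cH_n$. By \eqref{Fj} and (C3),
$r(F_1) \ge r(F) - \hom(F, S)\, r(\delta) \ge r(F)/2$. For $j \ge 1$, the group $\Hom(F_j, S[m])$
vanishes for $m \le j$ by construction, and for $m \ge j + 2$ by \eqref{hyp}. So
$\chi(F_1, S) \ge 0$ and $[F_{j+1}] = [F_j] - \chi(F_j, S)\delta$. Hence
$\chi(V, S) = (1 - a)^{n-2} \chi(F_1, S) \ge \chi(F_1, S)$, and \eqref{chi} gives
\begin{equation} \label{rV}
r(V) \ge r(F)/2 - O(\ell).
\end{equation}

\medskip
{\bf Step 2.} Let $A_0 \subset V$ be the part of the $\tau_n$-HN filtration with phases $> 1/2$.
Then $\re W(A_0) \le \re W(V) = -t\, r(V) + O(\ell)$. As long as there is a nonzero map
$A_i \to S[n]$, let $A_{i+1}$ be the part of its kernel with phases $> 1/2$, and let $B_i$ be the
quotient of the kernel by $A_{i+1}$. The quotient $A_i/A_{i+1}$ has $\re W < 0$, so
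$0 \le \re W(B_i) < t\, r(\delta)$. If $B_i \ne 0$, then $\lambda(B_i) \ge 1$. Since
$\sum \lambda(B_i) \le \ell$, we get $\sum m_{\tau_n}(B_i) = O(\ell)$. After $k$ steps,
\begin{equation} \label{steps}
0 \ge \re W(A_k) = \re W(A_0) + k\, t\, r(\delta) - O(\ell).
\end{equation}
So the process stops at some $A = A_k$ with $\Hom(A, S[n]) = 0$.

\medskip
{\bf Step 3.} Since $A \subset V$, we have $\Hom(S[n], A) = 0$. By Lemma~\ref{lift},
$\Hom(A, S[m]) = 0$ unless $m = n + 1$. Thus $\chi(A, S) \le 0$, and $r(A) \le C\|A\|_\delta$ by
\eqref{chi}. In $\overline\cH$, the object $A$ is isomorphic to a subobject of $F \in \cC^0$.
Such a subobject has no $\cC^+$-part. Therefore
$$
\theta(A) \le C\ell, \qquad r(A) \le C\big(|\theta(A)| + \ell\big).
$$
On the other hand, $\re W(A) \le 0$ means $-\theta(A) \le t\, r(A)$. If $Ct \le 1/2$, these
inequalities give $|\theta(A)| = O(\ell)$, and then $m_{\tau_n}(A) = O(\ell)$. Now \eqref{rV} and
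\eqref{steps} yield $k \ge r(F)/(2r(\delta)) - O(\ell)$.

The object $A_0$ is filtered by $A$, the $B_i$ and $k$ copies of $S[n]$, and
$\Hom(S[n], A_0) = 0$. By \eqref{superadd},
$$
\ext^1(S[n], A) + \sum_i \ext^1(S[n], B_i) \ge k \ge \frac{r(F)}{2r(\delta)} - O(\ell).
$$
The objects $A$ and $B_i$ have total mass $O(\ell)$, and $\ell \le \eps\, r(F)$. Passing to their
stable factors and letting $\eps \to 0$ proves the lemma.
\end{proof}

\begin{theorem} \label{rotation}
The stability conditions $\tau_2, \tau_4, \ldots$ have no mass-Hom bound and lie in pairwise
distinct components. Any finite number of them can be chosen with the same central charge.
\end{theorem}
\begin{proof}
The first claim is Lemma~\ref{unbounded}, and the last holds because every small $t$ is
allowed. Let $n' < n$. Let $B \in \cH_n$ be $\tau_n$-stable with $h = \ext^1(S[n], B) > 0$. Then
$B \not\cong S[n]$, so $B \in \cH_{n-1}$ by \eqref{Tj}. Using \eqref{Tj} repeatedly, we filter $B$ by
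$S[n-1]^{\oplus h}$, then by sums of copies of $S[n-2], \ldots, S[n'+1]$, and finally by an object of
$\cH_{n'}$. This is the filtration of $B$ by its cohomology objects for $\cH_{n'}$. Hence
$m_{\tau_{n'}}(B) \ge h\, m_{\tau_{n'}}(S)$. By Lemma~\ref{unbounded}, the ratio
$m_{\tau_{n'}}/m_{\tau_n}$ is unbounded.
\end{proof}

This proves Theorem~\ref{Intro-thm2}.

\section{\bf An algebra with a corner}

Let $p = 257$ and $R = \F_p[x]$. Let $z$ have order two, and put
$$
H = \SL_4(R) \times \langle z \rangle \subset \Gamma = \SL_{12}(R) \times \langle z \rangle.
$$
Both groups are finitely presented \cite{RS}. The group $H$ has property (T), as $\SL_4(R)$ is a
lattice in $\SL_4(\F_p(\!(x^{-1})\!))$. So $H^1(H, \pi) = 0$ for every unitary representation
$\pi$ \cite{BHV}. We write $e_{ij}$ for elementary matrices. The following is an analogue of the
main result of \cite{MS}.

\begin{lemma} \label{fixed}
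Every nonzero finite dimensional representation of $\SL_{12}(R)$ has finite image and contains
a nonzero vector fixed by $\SL_4(R)$.
\end{lemma}
\begin{proof}
The group $e_{12}(R)$ is abelian of exponent $p$, so it has finite image. The $b \in R$ with
$e_{12}(b)$ in the kernel therefore form a nonzero ideal $I$. By \cite{BMS}, the normal closure of
$e_{12}(I)$ is the congruence subgroup of level $I$. So the representation factors through
$\SL_{12}(R/I)$.

For a finite quotient $B$ of $R$ and $0 \le k \le 4$, let $H_k \subset \SL_4(B)$ be the subgroup
fixing the basis vectors $v_{k+1}, \ldots, v_4$. We prove by induction on $k$ that every nonzero
representation $V$ of $\SL_m(B)$, $m = 4 + 2k$, has a nonzero $H_k$-fixed vector. This is
trivial for $k = 0$, and $k = 4$ is the lemma.

We may assume that $V$ is irreducible and does not factor through $\SL_m$ of a proper quotient
of $B$. Each local factor of $B$ has a unique minimal ideal $J$, and $e_{m-1,m}(J)$ acts
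nontrivially. Since $V$ is a tensor product over the local factors, $e_{m-1,m}(B)$ has a nonzero
eigenspace $V_\psi$ for a character $\psi$ whose kernel contains no nonzero ideal. The space
$V_\psi$ is preserved by $\SL_{m-2}(B)$ and by
$$
X(a) = \prod_{i \le m-2} e_{i,m}(a_i), \qquad Y(b) = \prod_{i \le m-2} e_{m-1,i}(b_i),
\qquad a, b \in B^{m-2}.
$$
The commutator $[Y(b), X(a)]$ acts on it by $\psi(b \cdot a)$, which is a perfect pairing. Hence
$V_\psi = \bigoplus_a X(a)V'$, where $V' \ne 0$ is the space of vectors fixed by all $Y(b)$.
An element $g \in \SL_{m-2}(B)$ maps $X(a)V'$ to $X(ga)V'$. By induction $V'$ contains a vector
$v \ne 0$ fixed by $H_{k-1}$, the stabilizer of $v_k$ in $H_k$. Then
$\sum_{g \in H_k/H_{k-1}} g X(v_k) v$ is nonzero and fixed by $H_k$.
\end{proof}

View $\SL_{12}(R)$ as a group of $3 \times 3$ matrices over $M_4(R)$. As in \cite{EJ}, the subgroups
$$
G_1 = e_{12}(\F_p), \quad G_2 = e_{23}(\F_p), \quad
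G_3 = e_{31}\big(M_4(\F_p) + \F_p x\big) \times \langle z \rangle
$$
generate $\Gamma$. For $\{u, v, w\} = \{1, 2, 3\}$, the group $\Gamma_v = \langle G_u, G_w \rangle$ is
finite. In a unitary representation of $\Gamma_v$ without invariant vectors,
\begin{equation} \label{angle}
|\langle y, y' \rangle| \le \tfrac{1}{16} |y| |y'| \qquad
\text{if $y$ is fixed by $G_u$ and $y'$ by $G_w$}.
\end{equation}
Indeed, one of the two groups, say $G_u$, has order $p$, and $G_w$ together with the central
commutator subgroup generates an abelian normal subgroup of index $p$. An irreducible
representation is either a character or a sum of $p$ eigenlines of this subgroup. In the second
case $G_u$ permutes the lines cyclically and $G_w$ is trivial on at most one of them. This gives
the bound $p^{-1/2} < 1/16$.

Form the graph with vertices $1, 2, 3$ and, for $v < w$, one edge between $v$ and $w$ for each
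element of the set $\Gamma_v\Gamma_w$. A {\it triangle} is a triple
$f = (g_1, g_2, g_3) \in \Gamma_1 \times \Gamma_2 \times \Gamma_3$; its edges are the $g_v^{-1}g_w$.
Let $\mathbb E_f$ denote the average over all triangles, and let $a_e > 0$ be the proportion of
triangles containing the edge $e$. The edge labels define a surjection from the fundamental group
$\Phi$ of the graph onto $\Gamma$.

Let $Q$ be the quiver with an arrow from each edge to each of its two ends. A representation $M$
of $Q$ consists of spaces $V_v$, $W_e$ and maps $W_e \to V_v \oplus V_w$. Call $M$ {\it invertible}
if all its arrows are isomorphisms. This amounts to a representation of $\Phi$ on $V_1$. Put
$$
\theta_Q(M) = \sum_e a_e \dim W_e - \sum_v \dim V_v.
$$
Invertible representations are $\theta_Q$-semistable, since in a subrepresentation
$\dim W_e' \le \dim V_v'$ for both ends $v$ of $e$.

We define left exact functors $\cK_j$ on representations of $Q$. For a triangle $f$, let
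$\cK_f(M) \subset \bigoplus_{e \in f} W_e$ consist of the triples which agree in each $V_v$. For a
matrix $\varphi$ over $\Z[\Phi]$, write each element of $\Phi$ as a word in the arrows and their
inverses. In the equation $\varphi y = 0$, replace each occurrence of $\alpha^{-1}y'$ by a new
unknown $y''$ and add the equation $\alpha y'' = y'$. The resulting linear system makes sense for
every $M$. Let $\cK_\varphi(M)$ be its solution space. For invertible $M$ it is $\ker \varphi(M)$.
We let $j$ run through the following finite list:
\begin{enumerate}
\item[$\bullet$] the triangles $f$;
\item[$\bullet$] elements $\varphi_1, \ldots, \varphi_q \in \Z[\Phi]$ generating the kernel of the map
to $\Z[\Gamma]/\big((1 - z)(g - 1) : g \in \SL_{12}(R)\big)$ as a two-sided ideal;
\item[$\bullet$] the Fox Jacobian $\partial$ of a finite presentation of $H$, whose generators
$h_1, \ldots, h_k$ we lift to $\Phi$.
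\end{enumerate}
An invertible $M$ with all $\varphi_i(M) = 0$ is a representation $V = V_+ \oplus V_-$ of $\Gamma$,
where $z = 1$ on $V_+$, while $z = -1$ and $\SL_{12}(R)$ acts trivially on $V_-$. For such $M$,
the space $\cK_\partial(M)$ is the space of cocycles $Z^1(H, V)$. By Lemma~\ref{fixed} and
property (T),
\begin{equation} \label{Z1}
\dim \cK_\partial(M) = \dim V - \dim V^H = \dim V - \dim V_+^{\SL_4(R)}.
\end{equation}

\begin{lemma} \label{garland}
There are rational $c_j > 0$, a rational form $\ell$ with $\ell(1, \ldots, 1) = \sum c_j$, and
$\mu_0 > 0$ with the following property. For every representation $M$ of $Q$ which is
$\mu_0$-semistable for $\theta_Q$, there is a number $\cE \ge 0$ such that, with $n = \dim V_1$,
\begin{enumerate}
\item[(i)] $\ell(M) - \sum_j c_j \dim \cK_j(M) \ge c\,\cE$;
\item[(ii)] all $\dim V_v$ and $\dim W_e$ differ from $n$ by at most $C\cE$, and
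$\dim \cK_j(M) \le n + C\cE$ for all $j$;
\item[(iii)] if $\cE = 0$, then $M$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $\dim \cK_j$ are subadditive, so we may assume that $M$ is stable of slope $\mu$
with $|\mu| \le \mu_0$. By King \cite[Sect.~6]{Kin}, $M$ has Hermitian metrics with
$$
\sum_{\alpha \text{ from } e} \alpha^*\alpha = a_e - \mu \ \text{ on } W_e, \qquad
\sum_{\alpha \text{ to } v} \alpha\alpha^* = 1 + \mu \ \text{ on } V_v.
$$
For small $\mu_0$, each $W_e$ is thus a subspace of $V_v \oplus V_w$. Let $R_e$ be the reflection
which is $1$ on $W_e$ and $-1$ on $W_e^\perp$, and let $s_{e,v}$ be its diagonal block on $V_v$.
The second equation shows that $\sum_{e \ni v} a_e s_{e,v}$ has operator norm $O(|\mu|)$. Put
$$
\cE_0 = \sum_{e} \sum_{v \in e} a_e \|s_{e,v}\|^2.
$$
The eigenvalue $-1$ of $s_{e,v}$ has multiplicity at least $\dim V_v - \dim W_e$, and the
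eigenvalue $1$ of $s_{e,w}$ has multiplicity at least $\dim W_e - \dim V_v$. So all dimensions are
$n + O(\cE_0)$, and $|\mu| \dim M = |\theta_Q(M)| \le C\cE_0$. If $\cE_0 = 0$, then $M$ is invertible.

\medskip
{\bf Step 1: triangles.} Fix $f$. Put $N = \sum_v \dim V_v$ and $N_f = \sum_{e \in f} \dim W_e$.
The space $\bigoplus_{e \in f} (V_v \oplus V_w)$ has dimension $2N$, and has six summands, indexed
by the pairs $(e, v)$ with $v \in e$. On it consider $R_f = \bigoplus_{e \in f} R_e$, the involution
$J$ exchanging the two copies of each $V_v$, and the unitary operator $T = R_f J$. The fixed space
of $T$ is the sum of the spaces where $R_f = J = 1$ and where $R_f = J = -1$. The first is
$\cK_f(M)$. If their dimensions are $h$ and $h'$, then $h - h' = N_f - N$.

The operator $R_f$ preserves the edge of a summand, while $J$ changes it. Hence
$$
\tr T = 0, \qquad \tr T^2 = 2\kappa_f, \qquad \kappa_f := \sum_v \tr(s_{e,v}\, s_{e',v}),
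$$
where $e, e'$ are the two edges of $f$ at $v$. For the same reason $R_f J R_f$ has zero diagonal
blocks, whereas the diagonal blocks of $J R_f J$ are the six operators $s_{e,v}$. So
$$
\|T^3 - 1\|^2 = \|R_f J R_f - J R_f J\|^2 \ge \sum_{e \in f} \sum_{v \in e} \|s_{e,v}\|^2.
$$
Since $|1 + \zeta + \zeta^2| \ge |\zeta^3 - 1|/2$ on the unit circle, we have
$$
6N + 4\kappa_f = \|1 + T + T^2\|^2 \ge 9(h + h') + \tfrac14 \|T^3 - 1\|^2.
$$
It follows that
\begin{equation} \label{triangle}
\dim \cK_f(M) \le \frac{N_f}{2} - \frac{N}{6} + \frac{2}{9}\kappa_f
- \frac{1}{72} \sum_{e \in f} \sum_{v \in e} \|s_{e,v}\|^2.
\end{equation}
In particular, $\dim \cK_f(M) \le n + C\cE_0$.

We now average over $f$. The term of $\mathbb E_f\, \kappa_f$ at $v = 1$ is the average over
$g_1 \in \Gamma_1$ of $\tr(y(g_1) y'(g_1))$, where
$$
y(g_1) = \mathbb E_{g_2}\, s_{g_1^{-1}g_2, 1}, \qquad
y'(g_1) = \mathbb E_{g_3}\, s_{g_1^{-1}g_3, 1}.
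$$
The function $y$ is invariant under left translation by $G_3$, and $y'$ under $G_2$. Their means
$\bar y, \bar y'$ add up to $\sum_{e \ni 1} a_e s_{e,1}$, so
$\tr(\bar y \bar y') \le \|\bar y + \bar y'\|^2/4 \le C\mu^2 \dim M$. Apply \eqref{angle} to
$y - \bar y$ and $y' - \bar y'$, and do the same at the other vertices. We get
$\mathbb E_f\, \kappa_f \le \cE_0/32 + C\mu^2 \dim M$. The last term is at most $C\mu_0\cE_0$.
So for small $\mu_0$, \eqref{triangle} gives
\begin{equation} \label{average}
\mathbb E_f \dim \cK_f(M) \le \ell_0(M) - \cE_0/200, \qquad
\ell_0(M) := \mathbb E_f (N_f/2 - N/6).
\end{equation}
Note that $\ell_0(1, \ldots, 1) = 1$.

\medskip
{\bf Step 2: the relations $\varphi_i$.} Rescale the metrics on the $W_e$ so that each arrow
$\alpha: W_e \to V_v$ satisfies $\alpha\alpha^* = 1 + s_{e,v}$. Choose orthonormal bases, and add or
delete $O(\cE_0)$ basis vectors to make all dimensions $n$. By polar decomposition, each arrow is
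then within $O(\sqrt{\cE_0})$ of a unitary matrix. These unitary matrices define an invertible
representation, hence a unitary representation $u$ of $\Phi$ on $\C^n$.

The linear system defining $\cK_\varphi$, evaluated at these unitary matrices, is obtained from
$\varphi(u) \oplus 1$ by multiplying on both sides by matrices which are bounded in operator norm
together with their inverses. Comparing singular values, we find an orthogonal projection $\pi$ with
\begin{equation} \label{proj}
\rk \pi \ge \dim \cK_\varphi(M) - C\cE_0, \qquad \|\varphi(u)\pi\|^2 \le C\cE_0.
\end{equation}
For $\varphi = \varphi_i$ we have $\|\varphi_i(u)\|^2 \le C\cE_0 + C(n - \rk \pi)$. Hence
\begin{equation} \label{relations}
\dim \cK_{\varphi_i}(M) \le n + C\cE_0 - c\|\varphi_i(u)\|^2.
\end{equation}
Put $\cE_1 = \sum_i \|\varphi_i(u)\|^2$ and $\cE = \cE_0 + \cE_1$.

\medskip
{\bf Step 3: cocycles.} Let $d$ be the column $(h_i - 1)$, and let
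$\Delta = \partial^*\partial + dd^* \in M_k(\C[H])$. If $0$ were in the spectrum of $\Delta$ in
$M_k(C^*(H))$, then some unitary representation would have a nonzero cocycle orthogonal to all
coboundaries, contrary to property (T). So $\Delta$ is positive and invertible there. By the
Positivstellensatz for matrices over group algebras (see \cite{BN}), we can write
$\Delta - \kappa = \sum B_i^*B_i$ in $M_k(\C[H])$ with $\kappa > 0$. Lifted to $\C[\Phi]$, this identity
holds modulo the ideal generated by the $\varphi_i$. So at $u$ it holds up to an error of norm
$O(\sqrt{\cE_1})$.

Take $\pi$ from \eqref{proj} for $\varphi = \partial$. Let $\pi'$ be the projection onto
$\operatorname{im} \pi \cap \ker d(u)^*$, and let $b = \rk \pi' \ge \rk \pi - n$. Taking the trace
against $\pi'$ gives $\kappa b \le C\cE_0 + C\sqrt{b\,\cE_1}$. So $b \le C\cE$, and
\begin{equation} \label{cocycles}
\dim \cK_\partial(M) \le n + C\cE.
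\end{equation}

Finally, for a small rational $\beta > 0$, add to \eqref{average} the inequalities \eqref{relations}
multiplied by $\beta$ and the inequality \eqref{cocycles} multiplied by $\beta^2$. This proves (i)
with $\ell = \ell_0 + (q\beta + \beta^2) \dim V_1$.
\end{proof}

Add to $Q$ a source for each $j$, with an arrow for each unknown of the system defining $\cK_j$,
and impose the equations of that system as relations. We obtain a directed algebra $\Lambda_0$,
defined by relations with integer coefficients. A $\Lambda_0$-module is a pair $(M, U)$ consisting
of a representation $M$ of $Q$ and linear maps $U_j \to \cK_j(M)$.

\begin{theorem} \label{algebra}
The algebra $\Lambda_0$ has a corner.
\end{theorem}
\begin{proof}
Let $\delta = (1, \ldots, 1)$, and for a small rational $\gamma > 0$ put
$$
\lambda(M, U) = \ell(M) - \sum_j c_j \dim U_j, \qquad \theta = \theta_Q - \gamma\lambda.
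$$
Both forms vanish on $\delta$. Let $(M, U)$ be $\eps$-semistable, where $\eps < \gamma \min c_j$.
The maps $U_j \to \cK_j(M)$ are injective, because the simple module at $j$ has slope $\gamma c_j$.
A subrepresentation $M' \subset M$ gives a submodule $(M', 0)$. A quotient $M''$ of $M$, with the
images of the $U_j$ in $\cK_j(M'')$, gives a quotient module of dimension at most $C \dim M''$.
It follows that $M$ is $C\gamma$-semistable for $\theta_Q$. So Lemma~\ref{garland} applies if
$\gamma$ is small. It gives $\lambda \ge c\,\cE$ and $\dim U_j \le n + C\cE$. Since
$\sum c_j \dim U_j = \ell(M) - \lambda$, we also get $\dim U_j \ge n - C\lambda$. Hence all dimensions
are $n + O(\lambda)$, which is (C1).

For a representation $M$ of $Q$, let $\widehat M = (M, (\cK_j(M))_j)$. We claim that
\begin{equation} \label{subs}
\text{if $M$ is invertible, then every submodule of $\widehat M$ has } \theta \le 0.
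\end{equation}
Let $(M', U')$ be a submodule. The HN slopes of $M'$ for $\theta_Q$ are at most $0$. The factors with
slope less than $-\mu_0$ have total dimension at most $|\theta_Q(M')|/\mu_0$, and
Lemma~\ref{garland}~(i) applies to the others. So $\lambda(M', U') \ge -C|\theta_Q(M')|$, and
\eqref{subs} follows for small $\gamma$.

Let $M_0$ be the character of $\Gamma$ which is trivial on $\SL_{12}(R)$ and $-1$ on $z$. By \eqref{Z1},
$S = \widehat M_0$ has class $\delta$. By \eqref{subs}, it is $\theta$-semistable. Let $(M, U)$ be any
$\theta$-semistable module with $\lambda = 0$. Then $\cE = 0$, so $M$ is invertible and
$U_j = \cK_j(M)$ has dimension $n$ for all $j$. Thus all $\varphi_i(M) = 0$. By \eqref{Z1} and
Lemma~\ref{fixed}, $V_+ = 0$. So $(M, U)$ is a direct sum of copies of $S$. This proves (C2), and
with (C1) it shows that $S$ is stable.

Let $\F$ be a large finite field which is a quotient of $R$, and let $M$ be the regular
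representation of $\SL_{12}(\F)$, with $z = 1$. Then $\Hom(\widehat M, S) = 0$. By \eqref{Z1},
$$
\lambda(\widehat M) = c_\partial \dim V_1/|\SL_4(\F)|, \qquad
\theta(\widehat M) = -\gamma\lambda(\widehat M).
$$
Given $\eps > 0$, let $E \subset \widehat M$ be the part of the HN filtration with slopes $\ge -\eps$.
By \eqref{subs}, $E$ is $\eps$-semistable and $\dim \widehat M/E \le \gamma\lambda(\widehat M)/\eps$.
So $\lambda(E) + \hom(E, S) \le C_\eps \lambda(\widehat M)$. This is at most $\eps \dim E$ once $\F$ is
large enough, which proves (C3).
\end{proof}

\section{\bf Reduction to simplicial complexes}

For a finite simplicial complex $\Sigma$, let $\Lambda_\Sigma$ be the incidence algebra of its nonempty
faces. A module consists of spaces $M(s)$ and compatible maps $M(s) \to M(s')$ for $s \subset s'$.
We will pass from $\Lambda_0$ to such an algebra by Lemma~\ref{transfer}.

Let $\Lambda'$ be a directed algebra, and consider finitely many matrices whose entries are paths.
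Let $\cW$ be the category of finite dimensional modules on which these matrices are invertible.
These are the modules over the algebra $\Lambda''$ obtained by adjoining the inverses.

\begin{lemma} \label{localize}
Assume that $\Lambda''$ is finite dimensional, and that restriction to some set of vertices
identifies $\cW$ with $\md \Lambda$. Let $\theta_0$ and $\nu$ be rational forms such that
\begin{enumerate}
\item[(i)] every module in $\cW$ is $\theta_0$-semistable and has $\nu = 0$;
\item[(ii)] for small $\eps$, if $M$ is $\eps$-semistable and $\nu(M) \le \eps \dim M$, then the kernels
and cokernels of the given matrices on $M$ have dimension at most $C\eps \dim M$.
\end{enumerate}
If $\Lambda$ has a corner, then so does $\Lambda'$.
\end{lemma}
\begin{proof}
Let $M \ne 0$ be as in (ii). Choosing generalized inverses, we let the free algebra on the generators
of $\Lambda''$ act on $M$ so that each of the finitely many defining relations has rank
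$O(\eps) \dim M$. Let $w_1 = 1, w_2, \ldots, w_k$ lift a basis of $\Lambda''$. For each generator $g$,
some expression $g w_i - \sum_j c_{ij} w_j$ lies in the ideal of relations, so it also has rank
$O(\eps) \dim M$. For small $\eps$, these finitely many expressions kill a common vector $v \ne 0$.
The span of the $w_i v$ is then a nonzero submodule of $M$ lying in $\cW$. Dually, $M$ has a nonzero
quotient in $\cW$. If $M$ is stable, it follows that $M$ has slope $0$ and lies in $\cW$.

Thus every stable $M \notin \cW$ of small slope has $\nu(M) > \eps \dim M$. By (i), the stable factors
of a module in $\cW$ lie in $\cW$. So $\cW$ is exposed for $\sigma_{\theta_0}$, and
Lemma~\ref{transfer} applies.
\end{proof}

\begin{theorem} \label{simplicial}
There is a finite simplicial complex $\Sigma$ such that $\Lambda_\Sigma$ has a corner.
\end{theorem}
\begin{proof}
Call a finite category {\it directed} if its objects can be numbered so that every nonidentity
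morphism increases the number.

\medskip
{\bf Step 1: the algebra of some directed category has a corner.}
By adding arrows for partial sums and for zero, we can present $\Lambda_0$ by an acyclic quiver with
relations $x_1 + x_2 = x_3$, where the $x_i: a \to b$ are parallel paths of positive length. For each
such relation, add vertices $m, b', o$ and arrows
$$
f: a \to m, \quad p_1, p_2, p_3: m \to b, \quad i_1, i_2: b' \to m, \quad j: b' \to b, \quad
b' \to o \to b.
$$
Let $k$ be the path $b' \to o \to b$. Replace the relation by
$$
p_l f = x_l \ \ (l = 1, 2, 3), \qquad p_1i_1 = p_2i_2 = p_3i_1 = p_3i_2 = j, \qquad p_1i_2 = p_2i_1 = k.
$$
All relations are now equalities of paths, so we get the algebra $\Lambda'$ of a directed category.
Invert the maps $j$, $(i_1, i_2): M_{b'}^{2} \to M_m$ and $0 \to M_o$. Then $p_3 = p_1 + p_2$, and the
resulting modules, of any dimension, are exactly the $\Lambda_0$-modules. In particular $\Lambda''$ is
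finite dimensional. Summing over the relations, put
$$
\theta_0 = \sum (\dim M_{b'} - \dim M_b), \qquad
\nu = \sum (\dim M_m - 2\dim M_{b'} + 3\dim M_o).
$$
Condition (i) of Lemma~\ref{localize} holds, since $j$ is injective on submodules.

Let $M$ be as in (ii), with $\eps < 1/4$. A nonzero vector of $\ker j \cap \ker k$ would generate a
submodule of slope at least $1/4$. So $j$ is injective on $\ker k$, and hence $(i_1, i_2)$ is injective on
$(\ker k)^2$. Therefore each term of $\nu$ is at least $\dim M_o$. Up to $O(\eps)\dim M$, we conclude
that $M_o = 0$, that $(i_1, i_2)$ is bijective, and that $j$ is injective. Since
$|\theta_0(M)| \le \eps \dim M$, the cokernels of the maps $j$ are small too. This proves (ii), so
$\Lambda'$ has a corner.

\medskip
{\bf Step 2: subdivision.} For a directed category $\cC$, let $\operatorname{sd} \cC$ be the set of chains
$s = (c_0 \to \cdots \to c_k)$, $k \ge 0$, of nonidentity morphisms. It is ordered by deleting objects
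and composing. Put $l(s) = c_k$. In the incidence algebra of $\operatorname{sd} \cC$, invert all the maps
$M(l(s)) \to M(s)$. The resulting modules are the representations of $\cC$: a morphism $f: c \to c'$
acts by $M(c) \to M(f) \cong M(c')$, and the chains with $k = 2$ give the composition law. Let
$M_{\ge c}$ and $M_{> c}$ be the submodules supported on the chains with $l(s) \ge c$ and $l(s) > c$. Put
$$
\theta_0(M) = \sum_s \big(\dim M(l(s)) - \dim M(s)\big), \qquad \nu(M) = -\sum_c \theta_0(M_{\ge c}).
$$
Again (i) is clear. If $M$ is as in (ii), then $\theta_0(M_{\ge c}) = O(\eps)\dim M$ for all $c$. The
submodule generated by $M(c)$ and $M_{>c}$ has
$$
\theta_0 = \theta_0(M_{>c}) + \sum_{l(s) = c} \dim \ker\big(M(c) \to M(s)\big).
$$
So the kernels are small. As $\theta_0(M_{\ge c}/M_{>c})$ is small, so are the cokernels. By
Lemma~\ref{localize}, a corner for $\cC$ gives one for $\operatorname{sd} \cC$.

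Apply Step 2 twice to the category from Step 1. The subdivision of a poset is the poset of faces
of a simplicial complex.
\end{proof}

\section{\bf Identify $\Lambda_\Sigma$-modules with bundles on a surface}

Let $\Sigma$ be as in Theorem~\ref{simplicial}. For its vertices $i$, choose distinct primes
$\ell_i \ge 5$. Let $G = \prod \mu_{\ell_i}$, a cyclic group of odd order $N$. Let $A_i$ be an abelian
variety with complex multiplication whose lattice is $\Z[\mu_{\ell_i}]$. The group $\mu_{\ell_i}$ acts on it,
and $H^1(A_i, \cO)^*$ contains exactly one character from each pair of inverse nontrivial characters,
with multiplicity one. Let $\chi_i$ be one that occurs. Put $A = \prod A_i$, and put
$\chi_s = \prod_{i \in s} \chi_i$ for each face $s$ of $\Sigma$.

Let $Y \subset \mathbb P^3$ be the Fermat surface of degree $N$, with a generator of $G$ acting by
$\operatorname{diag}(\zeta, \zeta^{-1}, 1, 1)$, where $\zeta$ has order $N$. It is simply connected and has a
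nonzero invariant $2$-form. The action is free outside $N$ fixed points, where the tangent weights are
$(\zeta, \zeta^{-1})$. Let $L$ be the pullback of a sufficiently ample line bundle on $(Y \times A)/G$, and
let $T = T_0A$. Let $\W X \subset Y \times A$ be the zero locus of a general invariant section of $L \otimes T$.

\begin{lemma} \label{surface}
$\W X$ is a smooth connected surface containing $(Y \times A)^G$, and $\pi_1(\W X) = \pi_1(A)$.
The minimal resolution $X$ of $\W X/G$ is a simply connected minimal surface of general type, and
$\D^b(X) \cong \D^b_G(\W X)$.
\end{lemma}
\begin{proof}
On the free locus, smoothness is Bertini's theorem. The points with a given stabilizer $G' \ne 1$ form a
set of dimension $d = \dim T^{G'}$. Invariant sections generate the $G'$-invariant $1$-jets at each of them.
Vanishing of the section is $d$ conditions, and singularity of its derivative along $A$, which lies in
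$\operatorname{End}_{G'}(T)$, is one more. So $\W X \to Y$ is \'etale at all points with nontrivial stabilizer.
Thus $\W X$ is smooth, and the stabilizers act through $\SL_2$. Every invariant section vanishes on
$(Y \times A)^G$, because $T^G = 0$.

By the Lefschetz theorem for zero loci of ample bundles \cite[Sect.~7.1]{Laz}, \cite{Oko}, the pair
$(Y \times A, \W X)$ is $2$-connected. By adjunction $K_{\W X}$ is ample, and $\W X/G$ has only rational double
points. So $X$ is minimal of general type. The equivalence is the McKay correspondence \cite{BKR}.
Finally,
$$
\Pi := \pi_1(\W X) \rtimes G = \prod_i \Z[\mu_{\ell_i}] \rtimes \mu_{\ell_i}
$$
is generated by the stabilizers of the lifts of the $G$-fixed points to the universal cover.
Hence $\pi_1(X) = 1$.
\end{proof}

We now work in $\D = \D^b_G(\W X)$, with $\omega = c_1(L)$ and with the stability condition
$\sigma_\omega = (r + i\theta_0, \cP)$ of \eqref{Zomega}. Slopes of sheaves are $\theta_0/\rk$. The line
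bundles $L_s = \cO \otimes \chi_s$ are stable of phase $0$. Their classes are linearly independent, as one
sees from their fibers at a fixed point. Let $\cW$ be their extension closure.

\begin{lemma} \label{window}
$\cW \cong \md \Lambda_\Sigma$.
\end{lemma}
\begin{proof}
The map $H^j(A, \cO) \to H^j(\W X, \cO)$ is bijective for $j \le 1$ and injective for $j = 2$. So pullback
identifies the corresponding category on $A$ with $\cW$. By the Fourier--Mukai transform \cite{Muk},
equivariant unipotent bundles on $A$ correspond to equivariant modules of finite length over the completed
local ring of the dual variety at $0$. After linearizing the action, these are the finite dimensional
nilpotent modules over $\operatorname{Sym} H^1(A, \cO)^*$ which are graded by the characters of $G$. Our
category consists of those supported in the degrees $\chi_s$. A variable can map degree $\chi_s$ to degree
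$\chi_{s'}$ only if it has degree $\chi_i$ and $s' = s \sqcup \{i\}$. Commutativity of the variables is
exactly the compatibility of the maps $M(s) \to M(s')$.
\end{proof}

For $E \in \D$, let $w(E)$ be the total multiplicity of the characters other than the $\chi_s$ in the
derived fibers of $E$ at the $G$-fixed points, counted with signs. This is a rational form, and it is
nonnegative on vector bundles. A flat unitary $G$-bundle is the same as a unitary representation of $\Pi$.
If it is irreducible, then its rank is at most $N$, and
\begin{equation} \label{wflat}
w = 0 \ \text{ if and only if it is one of the } L_s.
\end{equation}
Indeed, it is a tensor product of irreducible representations of the factors
$\Z[\mu_{\ell_i}] \rtimes \mu_{\ell_i}$. Suppose that one of these is nontrivial on the lattice. If it has
dimension $\ell_i$, then $\mu_{\ell_i}$ acts with all its characters. If it has dimension one, then each
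character of $\mu_{\ell_i}$ occurs at one of the fixed points of $A_i$. In both cases $w > 0$.

We need to control stable bundles which are only nearly flat. Fix a $G$-invariant K\"ahler metric in the
class $\omega$. In the next lemma $V$ runs through a sequence, $n = \rk V$, and $o(n)$ denotes a quantity
whose ratio to $n$ tends to $0$.

\begin{lemma} \label{flat}
Let $V$ run through slope-stable $G$-bundles with $\theta_0(V) = o(n)$ and $\ch_2(V) = o(n)$. Then there are
flat unitary $G$-bundles $V^\flat$ of rank $n$ such that
\begin{enumerate}
\item[(i)] $\|[V] - [V^\flat]\| = o(n)$;
\item[(ii)] if $V' \subset V^\flat$ is a flat summand of corank $o(n)$ which is a direct sum of bundles $L_s$,
and $M$ is a fixed $G$-bundle, then $h^0(V \otimes M)^G \le h^0(V' \otimes M)^G + o(n)$. The same holds for
the duals of $V$ and $V'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Donaldson's theorem \cite{Don}, $V$ has a $G$-invariant Hermitian--Einstein metric. By the Chern--Weil
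formula, its curvature satisfies $\int \|F\|^2 = o(n)$. In particular, $c_1(V) = o(n)$ numerically.

\medskip
{\bf Step 1: a comparison map.} On a convex coordinate ball, the connection form in the radial gauge
centered at $x$ satisfies
$$
\|\mathbf A_x(y)\| \le C\int_0^1 \|F((1 - t)x + ty)\|\, dt.
$$
Square and integrate over $x$ and $y$, changing variables in $x$ for $t \le 1/2$ and in $y$ for $t \ge 1/2$.
We find an $x$ with $\int \|\mathbf A_x\|^2 \le C \int \|F\|^2 = o(n)$.

Cover the universal cover of $\W X$ by the $\Pi$-translates of finitely many small convex geodesic balls.
Index these balls $U_a$ by a free $\Pi$-set. We obtain $\Pi$-equivariant unitary frames $\mathbf e_a$ of $V$ on
the $U_a$ whose connection forms have $L^2$-norm $o(\sqrt n)$. The transition functions $g_{ab}$ then have
derivatives of $L^2$-norm $o(\sqrt n)$. By the Poincar\'e inequality, each is within $o(\sqrt n)$ in $L^2$ of a
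constant unitary matrix. These constants can be chosen $\Pi$-invariant, and they satisfy the cocycle
condition up to $o(\sqrt n)$.

The nerve of the cover, formed with ordered simplices, is simply connected, and $\Pi$ acts freely on it with
finitely many orbits of cells in each dimension. So the constants define an approximate representation of
$\Pi$. Hadwin and Shulman \cite{HS} proved that for a virtually abelian group, unitary $n \times n$ matrices
satisfying the relations up to $o(\sqrt n)$ are within $o(\sqrt n)$ of a unitary representation. Hence the
$g_{ab}$ are within $o(\sqrt n)$ of an exact constant invariant cocycle. It defines $V^\flat$, with flat frames
$\mathbf e_a^\flat$. With an equivariant partition of unity $\rho_a$, put
$u = \sum_a \rho_a \mathbf e_a^\flat \mathbf e_a^{-1}$. This is a smooth $G$-equivariant map $V \to V^\flat$ of
operator norm at most $1$, and
\begin{equation} \label{u}
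\int \|\nabla u\|^2 + \|u^*u - 1\|^2 = o(n).
\end{equation}
The estimate persists if we compose $u$ with the projection to a flat summand $V'$ of corank $o(n)$.

\medskip
{\bf Step 2: counting sections.} Fix a Hermitian $G$-bundle $M$. Assume that the nonzero eigenvalues of
$\bar\partial^*\bar\partial$ on sections of $V' \otimes M$ are bounded below along the sequence. We claim that
\begin{equation} \label{count}
h^0(V \otimes M)^G \le h^0(V' \otimes M)^G + o(n).
\end{equation}
The mean curvature of $V \otimes M$ is bounded in operator norm. By the Bochner formula and the mean value
inequality, holomorphic sections satisfy $\sup |s| \le C\|s\|_{L^2}$. So for an orthonormal basis $s_j$ of
$H^0(V \otimes M)^G$ and any linear map $B$ on the fiber at $x$, we have $\sum_j |Bs_j(x)|^2 \le C\|B\|^2$.
Let $\mathbf U: H^0(V \otimes M)^G \to L^2(V' \otimes M)^G$ be given by $u$. By \eqref{u},
$$
\|\mathbf U^*\mathbf U - 1\|^2 = o(n), \qquad \|\bar\partial\, \mathbf U\|^2 = o(n).
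$$
If $P$ is the projection onto holomorphic sections, our assumption gives
$\|\mathbf U - P\mathbf U\|^2 = o(n)$. So the kernel of $P\mathbf U$ has dimension $o(n)$, which proves
\eqref{count}. In the situation of (ii) the assumption holds, since there are only finitely many $L_s$. The
argument applies equally to the duals.

\medskip
{\bf Step 3: classes.} Let $M$ be a fixed $G$-bundle twisted by a high power of $L$, so that
$M \otimes K_{\W X}^{-1}$ is Nakano positive and $H^2(V \otimes M) = 0$. By the Bochner--Kodaira--Nakano
inequality, $V^\flat \otimes M$ has no higher cohomology, and the assumption of Step 2 holds for
$V' = V^\flat$. So for each character $\chi$ of $G$,
$$
\chi^G(V \otimes M \otimes \chi) \le \chi^G(V^\flat \otimes M \otimes \chi) + o(n),
$$
where $\chi^G$ is the invariant part of the Euler characteristic. By Riemann--Roch, the sums of the two sides
over all $\chi$ agree up to $o(n)$. Hence each of these inequalities is an equality up to $o(n)$. Such bundles
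$M$ span the numerical Grothendieck group, so (i) follows.
\end{proof}

\begin{lemma} \label{gap}
There are $c, \mu_0 > 0$ such that every slope-stable $G$-bundle $V$ with slope in $[-\mu_0, \mu_0]$, other
than the $L_s$, satisfies $-\ch_2(V) + w(V) \ge c \rk V$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such bundles with $\theta_0(V) = o(n)$ and $-\ch_2(V) + w(V) \le o(n)$. By the
Bogomolov inequality and $w(V) \ge 0$, both $\ch_2(V)$ and $w(V)$ are $o(n)$. By Lemma~\ref{flat}~(i),
$w(V^\flat) = o(n)$. By \eqref{wflat}, after passing to a subsequence, $V^\flat$ has a summand
$V' = \bigoplus_{s \in I} L_s^{\oplus n_s}$ of corank $o(n)$, where $I \ne \emptyset$ is fixed and all $n_s \ge cn$.

Let $s \in I$ be maximal, so that $\Ext^1(L_s, V') = 0$. By Serre duality and Lemma~\ref{flat}~(ii),
$\ext^2(L_s, V) \le \ext^2(L_s, V') + o(n)$. Hence
\begin{align*}
\hom(L_s, V) &\ge \chi(L_s, V) - \ext^2(L_s, V) \\
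&\ge \chi(L_s, V') - \ext^2(L_s, V') - o(n) = n_s - o(n) > 0.
\end{align*}
In the same way, $\Hom(V, L_{s'}) \ne 0$ for a minimal $s' \in I$. Since $V$ is stable, it has slope $0$ and is
isomorphic to $L_s$. This is a contradiction.
\end{proof}

\begin{proposition} \label{W-exposed}
The subcategory $\cW$ is exposed for $\sigma_\omega$.
\end{proposition}
\begin{proof}
Choose a rational $\eps \in (0, 1)$ with $\eps|w(E)| \le m_{\sigma_\omega}(E)/4$ for all $E$, and put
$\nu = -\ch_2 + \eps w$. This form vanishes on $\cW$. If $E' \in \cP((-1/4, 1/4))$, then its mass is at most
$2r(E')$, so
\begin{equation} \label{nu1}
\nu(E') \ge r(E')/2 - \omega^2 \rk(E')/2.
\end{equation}
In particular $\nu \ge r/2$ on $T[-1]$ for $0$-dimensional sheaves $T$. By Lemma~\ref{gap} and the Bogomolov
inequality, after decreasing $\mu_0$, the bundles in that lemma satisfy $\nu(V) \ge c \rk V$. Since also
$\nu(V) \ge -\ch_2(V)$, they satisfy $\nu(V) \ge c\, r(V)$. This settles the stable objects of phase $0$.
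Taking stable factors and double duals, we also get
\begin{equation} \label{nu2}
\nu(Q) \ge c\, r(Q)
\end{equation}
for every torsion free $G$-sheaf $Q$ whose HN slopes lie in $[-\mu_0, \mu_0] \setminus \{0\}$.

Let $E$ be stable with phase in $(-\eta_0, \eta_0) \setminus \{0\}$. We write $[E] = [Q] + [E']$ as follows.

\medskip
{\bf Case 1: $\phi(E) > 0$.} Let $Q$ be the quotient of the cohomology sheaf $\mathcal H^0(E)$ by its torsion and its
HN factors of slope $> \mu_0$. The slopes of $Q$ lie in $(0, \mu_0]$. Let $E'$ be the kernel of $E \to Q$ in
$\cP((0,1])$. Then $E' \in \cP((0, \eta_0))$ and $\rk E' \le \rk \mathcal H^0(E') \le \theta_0(E)/\mu_0$.

\medskip
{\bf Case 2: $\phi(E) < 0$.} Now $E[1] \in \cP((0,1))$. The sheaf $\mathcal H^0(E)$ is torsion free, and its slopes
are negative because $E[1]$ has no subobject of phase $1$. Let $Q \subset \mathcal H^0(E)$ be the part with slopes
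$\ge -\mu_0$, and let $E'[1]$ be the quotient of $E[1]$ by $Q[1]$. Then $E' \in \cP((-\eta_0, 0])$ and
$\rk E' \le |\theta_0(E)|/\mu_0$.

\medskip
In both cases \eqref{nu1} and \eqref{nu2} give $\nu(E) \ge c\, r(E) - C|\theta_0(E)|$. For small $\eta_0$, the
support property now yields $\nu(E) \ge c\|E\|$.
\end{proof}

\begin{theorem} \label{final}
The surface $X$ of Lemma~\ref{surface} has all the properties stated in Theorem~\ref{Intro-thm1}.
\end{theorem}
\begin{proof}
By Theorem~\ref{simplicial}, Lemma~\ref{window}, Proposition~\ref{W-exposed} and Lemma~\ref{transfer}, there are
arbitrarily small deformations $\sigma$ of $\sigma_\omega$ with a corner at a bundle $S \in \cW$. We check
\eqref{hyp}. The bundle $S$ is simple and rigid, and the trace shows that $\Ext^2(S, S)$ contains
$H^2(\W X, \cO)^G$. This space is nonzero, since $Y$ has a nonzero invariant $2$-form. So $\chi(S,S) \ge 2$.
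By Serre duality,
$$
\Hom(E, S[j]) \cong \Hom(S \otimes K_{\W X}^{-1}, E[2-j])^*.
$$
The bundle $S \otimes K_{\W X}^{-1}$ is filtered by twists of $K_{\W X}^{-1}$ by characters. Like every sheaf,
$K_{\W X}^{-1}$ has $\sigma_\omega$-phases greater than $-1$. So if $\sigma$ is close to $\sigma_\omega$ and $\eta$ is
small, the group above vanishes whenever $\phi^+_\sigma(E) \le \eta$ and $j \ge 3$.

Theorem~\ref{rotation} and the equivalence $\D^b(X) \cong \D^b_G(\W X)$ now give (i) and (ii). Having a mass-Hom
bound is preserved by autoequivalences and is constant on components. Geometric stability conditions on $X$ have
such a bound, so (iii) follows from (ii).
\end{proof}

\end{document}
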